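\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\len}{length}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sm}{\mathcal{S}_m}

\begin{document}

\title{A uniform bound for integral points on elliptic curves over $k(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
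\maketitle

\begin{abstract}
We prove that, over a field $k$ of characteristic $0$, the number of solutions in $k[t]$ of $y^2=x^3+f(t)$, with $f$ nonconstant and sixth-power free, is bounded by an absolute constant. The bounds of Hindry--Silverman and of Gillibert--Hallouin--Levin are exponential in the Mordell--Weil rank. Our result holds for every nonconstant minimal Weierstrass equation. It extends to $S$-integral points over any function field of characteristic $0$, with a constant depending only on the genus and on $\#S$. The proof combines Riemann--Roch on spaces of Witt jets with a zero estimate on the group of Witt vectors. In characteristic $p$ uniformity can fail, and we obtain a bound polynomial in $\deg f$ as long as $(\deg f)/p$ stays bounded.
\end{abstract}

\section{Introduction}

Let $k$ be a field in which $6$ is invertible, and let $E$ be an elliptic curve over $k(t)$ with equation
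\begin{equation}\label{eq:E}
y^2=x^3+a_4x+a_6,\qquad a_4,a_6\in k[t].
\end{equation}
We assume that $a_4$ and $a_6$ are not both constant, and that the equation is \emph{minimal}: no nonconstant $u\in k[t]$ satisfies both $u^4\mid a_4$ and $u^6\mid a_6$. Our aim is to bound the size of the set $E(k[t])$ of polynomial solutions. Minimality cannot be dropped, since any finite set of affine points becomes integral after rescaling.

In characteristic $0$, the finiteness of $E(k[t])$ goes back to Lang \cite{Lang}. Hindry and Silverman \cite{HS} proved that $\#E(k[t])\leq 144\cdot 10^{7.1r}$, where $r$ is the rank of $E(k(t))$. For the curves $y^2=x^3+f(t)$, Gillibert, Hallouin and Levin \cite[Theorem~1.1]{GHL} obtained much smaller bounds by descent, under conditions on the degree $d$ of $f$ and on the multiplicities of its roots. For squarefree $f$, their bounds are $2^{r+2}-2\leq 2^{2d}-2$ if $3\nmid d$, and $3^{d+1}-3$ if $d$ is odd. Further estimates can be found in \cite{Sedunova,GHL25}. All of these grow with the rank or with the degree. It is not known whether ranks over $\mathbb{C}(t)$ are bounded; the record, $76$, is held by a curve with $j$-invariant $0$ \cite{LZ}.

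We show that the dependence on the rank and on the degree can be removed altogether.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic $0$, and let $E$ be as above. Then
$$
\#E(k[t])\leq C_0:=\exp(\exp(101)).
$$
In particular, this holds for $y^2=x^3+f(t)$, for every nonconstant sixth-power free $f\in k[t]$.
\end{thm}

We have not tried to optimize $C_0$. For curves of small rank, the bounds of \cite{GHL} remain far better.

Theorem~\ref{thm:main} has an analogue over every function field. Let $B$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $0$, and let $E$ be a nonconstant elliptic curve over $K=k(B)$. Let $\E\to B$ be its minimal regular model, $O$ the zero section, and $12\chi$ the degree of the minimal discriminant. Given a finite set $S\subset B$, we call a point $P\neq O$ of $E(K)$ \emph{$S$-integral} if the sections $P$ and $O$ meet only above $S$.

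\begin{thm}\label{thm:S}
Let $s=\#S$. The number of $S$-integral points of $E$ is
\begin{enumerate}
\item bounded by an effective constant depending only on $g$ and $s$;
\item at most $C_0$ if $\chi\geq e^{97}(g+s+1)$.
\end{enumerate}
\end{thm}

Lang's conjecture, proved in this setting in \cite{HS}, allows a factor exponential in the rank; by (i), this factor is unnecessary. Some hypothesis is needed in (ii): for $N\geq 3$, the universal curve over $X(N)$ has $\chi\geq g$, and it has $N^2-1$ torsion sections disjoint from $O$.

Both theorems are deduced from a bound for points of small height, integral or not.

\begin{thm}\label{thm:height}
Let $H\geq 0$ be an integer, and let $n=\lceil e^{2H+45}\rceil$. If $\chi\geq 4$ and $\chi>(2n+1)(2g-2)$, then
$$
\#\{P\in E(K)\mid (P\cdot O)\leq H\chi\}\leq (4n+4)^{2n+4}.
$$
\end{thm}

The results of \cite{GHL} also hold in positive characteristic, where Theorem~\ref{thm:main} is false. Examples with many integral points were given by Concei\c{c}\~ao \cite{Conceicao}. In this case we prove the following.

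\begin{thm}\label{thm:p}
Let $k$ be an algebraically closed field of characteristic $p\geq 5$. Let $E$ be given by $y^2=x^3+f(t)$, where $f$ is sixth-power free, has degree $d$, and has a simple root.
\begin{enumerate}
\item We have $\#E(k[t])\leq (2d)^{A(1+d/p)}$, where $A$ is an absolute constant.
\item If $f=t^{q+1}+1$, where $q\equiv 5\pmod 6$ is a power of $p$, then $\#E(k[t])\geq d^2$.
\end{enumerate}
\end{thm}

Thus, in the range $p\geq d-1$, the bound is polynomial in $d$, and only its exponent can be improved. Part (i) improves on the exponential bounds in $d$ once $p/\log d$ is large. For fixed $p$ and large $d$, it gives nothing new.

Let us describe the proof of Theorem~\ref{thm:height} and its sources. We reduce modulo a large prime $p$, and work on the space of points of $\E$ with values in truncated Witt vectors, studied by Greenberg \cite{Greenberg} and Buium \cite{Buium}. The Riemann--Roch computation of Green and Griffiths \cite{GG} adapts to this space. It produces a function vanishing to high order along every section of small height. With ordinary jets, one would get only a differential equation for these sections, and this is how we prove Theorem~\ref{thm:p}. With Witt jets, a zero estimate bounds the number of sections directly.

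The idea of using Witt jets in place of ordinary jets comes from the recently announced work of OpenAI on Vojta's conjecture. We know that work only through the accounts of Guo, Hou and Xie \cite{GHX1,GHX2}, who report that it places each rational or elliptic curve on a fixed surface of general type in a hypersurface of bounded degree not containing the surface. The tools developed below may therefore have counterparts there. We use none of its results, and we prove what we need, with constants independent of the surface. We also recall that Abramovich \cite{Abramovich} deduced from the Lang--Vojta conjecture a uniform bound for stably integral points over $\mathbb{Q}$. A similar deduction may be possible over function fields, but we know of no earlier statement of Theorems~\ref{thm:main}--\ref{thm:height}.

\section{Heights}

We keep the notation of Theorem~\ref{thm:S}, and write $F$ for the class of a fiber of $\E\to B$. We shall use the standard formulas
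\begin{equation}\label{eq:num}
K_\E\equiv(\chi+2g-2)F,\qquad c_2(\E)=12\chi,\qquad (P\cdot P)=-\chi\quad\text{for all } P\in E(K).
\end{equation}
The two lemmas of this section are well known in substance (compare \cite{Mason,HS}). We prove them in order to fix the constants.

\begin{lem}\label{lem:mason}
If $P$ is $S$-integral, then $(P\cdot O)\leq 24\chi+4g+2s$.
\end{lem}

\begin{proof}
We may assume that $(P\cdot O)>0$. Let $T$ be the union of $S$ and the places of bad reduction, so that $\#T\leq s+12\chi$. Write $E$ as $y^2=(x-e_1)(x-e_2)(x-e_3)$, choose $z_i$ with $z_i^2=x(P)-e_i$, and let $K'$ be the field generated over $K$ by the $z_i$. The four functions
$$
u=\frac{z_1\pm z_2}{z_1\pm z_3}
$$
and the field $K'$ are unchanged when the equation is rescaled. So at each place $v$ we may compute with an equation minimal at $v$.

If $v\notin T$, the elements $x(P)-e_i$ are integral, at most one of them is a nonunit, and their product is a square. Hence $K'/K$ is unramified at $v$. Moreover, the $z_i\pm z_j$ are units above $v$, because $z_i^2-z_j^2=e_j-e_i$. So $u$ and $1-u$ are units outside $T$, and the Riemann--Hurwitz formula gives
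$$
\deg u\leq [K':K]\max\{0,2g-2+\#T\}.
$$

If $P$ meets $O$ with multiplicity $\mu>0$ at $v$, then any extension of $v$ to $K'$ satisfies $v(z_i)=-\mu$ and $v(e_i)\geq 0$. For $j=2,3$, one of $z_1\pm z_j$ then has valuation $-\mu$, and the other has valuation at least $\mu$. So $v(u)\geq 2\mu$ for one of the four functions $u$. Counting their zeros, we get $2(P\cdot O)\leq 4\max\{0,2g-2+\#T\}$.
\end{proof}

\begin{lem}\label{lem:packing}
For $h\geq 0$, the number of $P\in E(K)$ with $(P\cdot O)\leq h$ is effectively bounded in terms of $g$, $\chi$ and $h$. If $\chi>0$, it is at most $2^{12\chi}\bigl(1+2\sqrt{1+h/\chi}\bigr)^{12\chi+4g}$.
\end{lem}

\begin{proof}
Suppose that $\chi>0$. By \cite[Theorem~8.6]{Shioda}, the height pairing satisfies $\langle P,P\rangle\leq 2\chi+2(P\cdot O)$, with equality on the subgroup of sections which meet the identity component of every fiber. This subgroup has index at most $2^{12\chi}$. In each of its cosets, our points lie in a ball of radius $\sqrt{2\chi+2h}$, and their mutual distances are at least $\sqrt{2\chi}$. The rank is at most $b_2(\E)\leq 12\chi+4g$, and we conclude by comparing volumes.

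If $\chi=0$, then $E$ is the twist of a constant curve $E_0$ by a connected \'etale cover $B'\to B$ with group $1\neq G\subset\operatorname{Aut}(E_0)$. A point $P$ is an equivariant map $B'\to E_0$ of degree $\#G\cdot(P\cdot O)$, and at most four such maps are constant. The degree is an integer-valued positive definite quadratic form on $\operatorname{Hom}(\operatorname{Jac}B',E_0)$, which has rank at most $24g$. The same volume argument applies.
\end{proof}

\section{Witt jets}\label{sec:jets}

Let $\kappa$ be an algebraically closed field of characteristic $p\geq 5$, let $W=W(\kappa)$, and fix $n\geq 1$. For a $\kappa$-algebra $R$, we let $\WW(R)$ be the $W$-algebra of truncated Witt vectors $a=(a_0,\dots,a_n)$. We write $[r]$ for Teichm\"uller representatives and $V$ for the shift. Giving $a_j$ and $b_j$ the degree $p^j$, we recall the following facts.
\begin{itemize}
\item[(W1)] The $i$-th component of $a\pm b$ is a homogeneous polynomial of degree $p^i$ in $a_0,\dots,a_i,b_0,\dots,b_i$.
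\item[(W2)] We have $a=\sum_i V^i[a_i]$ and $V^i[r]\cdot V^j[r']=V^{i+j}[r^{p^j}r'^{\,p^i}]$. In particular, the kernel of $\WW(R)\to R$ is nilpotent.
\item[(W3)] The $i$-th component of $ab$ is the sum of $a_0^{p^i}b_i$ and a homogeneous polynomial of degree $p^i$ in $b_0,\dots,b_{i-1}$, whose coefficients are polynomials in the $a_j$.
\end{itemize}

\begin{lem}\label{lem:subring}
Let $R$ be a domain with a valuation $v$ trivial on $\kappa$, and let $c\geq 0$. Then
$$
\Lambda(v,c):=\{a\in\WW(R)\mid v(a_i)\geq -c\,i\,p^i\text{ for all }i\}
$$
is a $W$-subalgebra of $\WW(R)$. If $a_0=1$ and $a^2\in\Lambda(v,c)$, then $a$ and $a^{-1}$ belong to $\Lambda(v,c)$.
\end{lem}

\begin{proof}
This set contains $\WW(\kappa)$. It is an additive group by (W1), and it is then stable under products by (W2). If $a_0=1$, then $a^2-1$ is nilpotent, and the binomial series expresses $a^{\pm1}$ as a polynomial in $a^2-1$ with coefficients in $\Z[1/2]$.
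\end{proof}

Let $X$ be a smooth $W$-scheme with irreducible special fiber $\bar X$. For an affine open subset $U$, the functor $R\mapsto U(\WW(R))$ is represented by an affine $\kappa$-scheme $JU$. Every $\varphi\in\OO(U)$ gives a Witt vector $(\varphi_0,\dots,\varphi_n)$ of functions on $JU$, where $\varphi_0$ is the reduction of $\varphi$. Suppose that $U$ is a \emph{chart}, that is, has \'etale coordinates $u_1,\dots,u_e$. The infinitesimal lifting property gives
$$
\OO(JU)=\OO(\bar U)[u_{j,i}\mid 1\leq j\leq e,\ 1\leq i\leq n].
$$
The $JU$ glue to a smooth irreducible scheme $JX\to\bar X$, functorial in $X$. We say that $u_{j,i}$ has \emph{level} $i$ and \emph{weight} $ip^i$. Elements of $\OO(\bar U)$ have weight $0$.

\begin{lem}\label{lem:chain}
For $\varphi\in\OO(U)$ and $i\geq 1$, the function $\varphi_i$ has weight at most $ip^i$, and
$$
\varphi_i=\sum_j\Bigl(\frac{\partial\varphi}{\partial u_j}\Bigr)_0^{p^i}u_{j,i}+(\text{a polynomial in the variables of level}<i).
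$$
\end{lem}

\begin{proof}
Let $v$ be the opposite of the weight. The ring $\Lambda(v,1)$ contains the Witt vectors attached to the $u_j$, and it surjects onto $\OO(\bar U)$ with nilpotent kernel. By existence and uniqueness of liftings for \'etale maps, the homomorphism $\OO(U)\to\WW(\OO(JU))$ factors through $\Lambda(v,1)$. This proves the first claim.

For the second, we work modulo the image of $V^{i+1}$, where only the variables of level $\leq i$ occur and the image of $V^i$ has square zero. Adding $\epsilon_j$ to $u_{j,i}$ amounts to adding $V^i[\epsilon_j]$ to $u_j$. This adds $\sum_j(\partial\varphi/\partial u_j)V^i[\epsilon_j]$ to $\varphi$, and we apply (W2).
\end{proof}

It follows that the functions of weight at most $m$ form a vector bundle $\Sm$ on $\bar X$, independent of the charts. To a monomial, attach $(l_n,\dots,l_1)$, where $l_i$ is its total degree in the variables of level $i$, and order these tuples lexicographically. By Lemma~\ref{lem:chain}, this defines a filtration of $\Sm$ whose graded pieces are
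\begin{equation}\label{eq:graded}
\bigotimes_{i=1}^n\Sym^{l_i}\bigl((\mathrm{Fr}^i)^*\Omega^1_{\bar X}\bigr),\qquad \sum_{i=1}^n ip^il_i\leq m,
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius of $\bar X$.

\section{A zero estimate}

We identify the additive group $\WW(\kappa)$ with $\Aff^{n+1}(\kappa)$, and we grade $\kappa[X_0,\dots,X_n]$ by $\deg X_i=p^i$. For a multi-index $\alpha$, we put $|\alpha|=\sum_i p^i\alpha_i$. Given a polynomial $R$, we use Witt vector addition to write
$$
R(X+Y)=\sum_\alpha R_\alpha(X)Y^\alpha.
$$
For $z\in\WW(\kappa)$, we let $\ord_zR=\min\{|\alpha| \mid R_\alpha(z)\neq 0\}$. This is the order of $R$ in the coordinates $Y=X-z$, where $Y_i$ has order $p^i$. By (W1), the $i$-th component of $X-z$ has degree at most $p^i$ in $X$.

\begin{prop}\label{prop:zero}
Let $R\neq 0$ have degree at most $D$, let $0<\nu\leq D$, and put $\theta=(n+1)D/\nu$. If $p>\theta^{n+1}$, then
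$$
\#\{z_0\mid z\in\WW(\kappa),\ \ord_zR>\nu\}\leq (n+1)^2\theta^{n+1}.
$$
\end{prop}

\begin{rmq}
The analogue for a vector group is false, as one sees by taking a power of $X_1$. The proof follows the usual pattern of zero estimates \cite{Philippon,Faltings}. The property of Witt vectors which makes the difference is the following one.
\end{rmq}

\begin{lem}\label{lem:tangent}
Let $Z\subsetneq\Aff^{n+1}$ be an irreducible closed subvariety, let $z$ be a general point of $Z$, and put $Y=X-z$. There is a polynomial $\phi$ with $\ord_z\phi\geq p$ which generates the same ideal of $\OO_{Z,z}$ as $Y_0$.
\end{lem}

\begin{proof}
For a polynomial $G$, let $\partial_jG$ be the coefficient of the monomial $Y_j$ in $G(X+Y)$. The $\partial_j$ form a basis of the translation-invariant derivations, and $\partial_j$ is homogeneous of degree $-p^j$. For $j<n$, the derivation $\partial_j^p$ is invariant and of degree $-p^{j+1}$, so it is a multiple of $\partial_{j+1}$. The addition law gives $\partial_jX_j=1$ and $\partial_jX_{j+1}=-X_j^{p-1}$. Hence $\partial_j^pX_{j+1}=-(p-1)!=1$, and
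$$
\partial_j^p=\partial_{j+1}.
$$
If the ideal of $Z$ were stable under $\partial_0$, it would therefore be stable under all the $\partial_j$. These span the tangent space of $\Aff^{n+1}$ at each point, so this is impossible.

Thus some $G$ vanishing on $Z$ satisfies $\partial_0G(z)\neq 0$ for general $z\in Z$. In the coordinates $Y$, we have $G=Y_0u+\phi(Y_1,\dots,Y_n)$, where $u(z)\neq 0$ and $\phi$ has no constant term. This $\phi$ has the required properties.
\end{proof}

We shall use a weighted form of B\'ezout's inequality. Let $\rho:\Aff^{n+1}\to\Aff^{n+1}$ be the map $X_i=U_i^{p^i}$. It is bijective, finite and flat, of degree $w=\prod_i p^i$. For a subvariety $Z$, let $\deg Z$ be the ordinary degree of the cycle $\rho^*[Z]$. Then:
\begin{itemize}
\item[(B1)] If $Z$ runs over the components of codimension $c$ of the scheme $G_1=\dots=G_c=0$, and $\mu_Z$ denotes their multiplicities, then $\sum_Z\mu_Z\deg Z\leq\prod_i\deg G_i$.
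\item[(B2)] If $z$ is a smooth point of $Z$, and the polynomials $g_1,\dots,g_e$ form a system of parameters of $\OO_{Z,z}$, then $w\cdot\len\OO_{Z,z}/(g)\leq\deg Z\cdot\prod_i\deg g_i$.
\item[(B3)] If $G_0,\dots,G_n$ form a system of parameters of $\OO_{\Aff^{n+1},z}$, then $w\cdot\len\OO_{\Aff^{n+1},z}/(G)\geq\prod_i\ord_zG_i$.
\end{itemize}
Indeed, after pulling back by $\rho$, (B1) and (B2) are the usual B\'ezout inequality \cite[\S12.3]{Fulton}. After the substitution $Y_i=U_i^{p^i}$, (B3) says that an intersection multiplicity of hypersurfaces is at least the product of their multiplicities \cite[\S12.4]{Fulton}.

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
By (W1), we have $\deg R_\alpha\leq D$. Also by (W1), every monomial of $R(z+Y'+Y)$ has degree at least $\ord_zR$ in $(Y',Y)$. The coefficient of $Y^\alpha$ in this polynomial is $R_\alpha(z+Y')$, so that
\begin{equation}\label{eq:ordder}
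\ord_zR_\alpha\geq\ord_zR-|\alpha|.
\end{equation}
Put $\eta=\nu/(n+1)$. For $0\leq j\leq n+1$, let $\Sigma_j=\{z\mid\ord_zR>j\eta\}$. This is the common zero set of the $R_\alpha$ with $|\alpha|\leq j\eta$. At a point of $\Sigma_{n+1}$, the $n+2$ sets $\Sigma_0\supset\dots\supset\Sigma_{n+1}$ have local dimensions between $0$ and $n$, so two consecutive dimensions agree. Hence every point of $\Sigma_{n+1}$ lies on a common irreducible component of $\Sigma_j$ and $\Sigma_{j+1}$, for some $j\leq n$.

Fix $j$, and fix a codimension $1\leq c\leq n+1$. It suffices to prove that there are at most $\theta^c$ such common components $Z$ of codimension $c$, and that $X_0$ is constant on each of them.

Let $G_1,\dots,G_c$ be general linear combinations of the $R_\alpha$ with $|\alpha|\leq j\eta$. Each $Z$ is a component of $\Sigma_j$, hence of the scheme $G_1=\dots=G_c=0$. By (B1),
\begin{equation}\label{eq:upper}
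\sum_Z\mu_Z\deg Z\leq D^c=\theta^c\eta^c.
\end{equation}
Since $Z\subset\Sigma_{j+1}$, the $G_i$ have order greater than $\eta$ at every point of $Z$, by \eqref{eq:ordder}.

Let $e=\dim Z$, let $z$ be a general point of $Z$, and put $Y=X-z$. The ring $\OO_{\Aff^{n+1},z}/(G)$ is Cohen--Macaulay, and its reduction is the regular ring $\OO_{Z,z}$. For any system of parameters $g_1,\dots,g_e$ of $\OO_{Z,z}$, the associativity formula for multiplicities and (B3) therefore give
\begin{equation}\label{eq:lower}
w\mu_Z\cdot\len\OO_{Z,z}/(g)=w\cdot\len\OO_{\Aff^{n+1},z}/(G,g)\geq\eta^c\prod_{i=1}^e\ord_zg_i.
\end{equation}

We first take for the $g_i$ general linear combinations of $Y_0^{p^n},Y_1^{p^{n-1}},\dots,Y_n$. They have order $p^n$ and degree at most $p^n$. From \eqref{eq:lower} and (B2) we get $\mu_Z\deg Z\geq\eta^c$. By \eqref{eq:upper}, there are at most $\theta^c$ components $Z$.

Now suppose that $X_0$ is not constant on $Z$. With $g_2,\dots,g_e$ general as before, $(Y_0,g_2,\dots,g_e)$ is a system of parameters of $\OO_{Z,z}$. By Lemma~\ref{lem:tangent}, it generates the same ideal as $(\phi,g_2,\dots,g_e)$. We apply (B2) to the first system and \eqref{eq:lower} to the second. Since $\deg Y_0=1$ and $\ord_z\phi\geq p$, we get $\mu_Z\deg Z\geq p\eta^c$. This contradicts \eqref{eq:upper}, because $p>\theta^c$.
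\end{proof}

\section{Upper bounds for the number of points}\label{sec:bounds}

\subsection{Reduction modulo $p$}\label{subsec:red}

Let $E$, $H$ and $n$ be as in Theorem~\ref{thm:height}, and fix an equation $y^2=x^3+a_4x+a_6$ for $E$ over $K$. Let $\mathcal P$ be a finite set of points $P\notin E[2]$ with $(P\cdot O)\leq H\chi$, whose $x$-coordinates are pairwise distinct. We put
$$
\theta=(n+1)(12n+7).
$$

Choose a nonempty affine open subset $B^\circ\subset B$ with an \'etale coordinate $t$, over which $\E$ is the smooth cubic given by our equation. We shrink it so that the $x(P)$ are regular, and the $y(P)$ and $x(P)-x(P')$ are units, for all $P\neq P'$ in $\mathcal P$. All these data descend to a finitely generated subring of $k$. After localization, this ring is smooth over $\Z$, the models of $B$ and $\E$ are smooth and projective over it with geometrically connected fibers, and the model of $B^\circ$ has nonempty fibers. For every large prime $p$, the ring has a homomorphism to $\kappa=\overline{\F}_p$, which lifts to $W=W(\kappa)$ by smoothness.

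We fix such a prime $p>\theta^{n+1}$, and from now on regard $B$, $\E$, $O$ and the sections $P\in\mathcal P$ as defined over $W$. The genus, the Chern numbers and the intersection numbers are unchanged on the special fiber $\bar\E\to\bar B$. For an integer $M\geq 1$, we put
$$
m=(2n+1)M,\qquad L=\OO_{\bar\E}\bigl(MO-M(H+2)\chi F\bigr).
$$

\subsection{The auxiliary section}

\begin{lem}\label{lem:RR}
For $M$ large enough, there is a nonzero section $Q\in H^0(\bar\E,\Sm\otimes L)$.
\end{lem}

\begin{proof}
On a smooth fiber, $\Omega^1_{\bar\E}$ is an extension of trivial line bundles. By \eqref{eq:graded}, the restriction of $\Sm^\vee\otimes L^{-1}\otimes K_{\bar\E}$ to such a fiber is an iterated extension of line bundles of degree $-M$. So this bundle has no nonzero section, and $H^2(\bar\E,\Sm\otimes L)=0$ by Serre duality. It remains to show that the Euler characteristic of $\Sm\otimes L$ is positive.

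Let $\xi,\xi'$ be the Chern roots of $\Omega^1_{\bar\E}$. By \eqref{eq:graded}, those of $\Sm$ are the classes $\lambda\xi+\lambda'\xi'$, where
$$
\lambda=\sum_{i=1}^np^i\beta_i,\qquad\lambda'=\sum_{i=1}^np^i\beta_i',\qquad \beta_i,\beta_i'\in\Z_{\geq 0},\qquad\sum_{i=1}^n ip^i(\beta_i+\beta'_i)\leq m.
$$
Let $\mathbf E$ denote the average over all such $(\beta,\beta')$. By Riemann--Roch, the Euler characteristic divided by the rank is $\frac12I+O(M)$, where
$$
I=\mathbf E\bigl[(\lambda\xi+\lambda'\xi'+L)^2\bigr]=L^2+2\,\mathbf E[\lambda]\,(L\cdot K_{\bar\E})-12\chi\,\mathbf E\bigl[(\lambda-\lambda')^2\bigr].
$$
Here we used the symmetry between $\lambda$ and $\lambda'$, together with $(\xi+\xi')^2=0$ and $\xi\xi'=12\chi$.

As $M\to\infty$, the points $(ip^i\beta_i/m,\,ip^i\beta_i'/m)_i$ become equidistributed in the simplex $\{s_j\geq 0,\ \sum s_j\leq 1\}$ of $\mathbb R^{2n}$. On this simplex, $s_j$ has mean $1/(2n+1)$, and $s_js_l$ has mean $(1+\delta_{jl})/((2n+1)(2n+2))$. Therefore
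$$
\frac{\mathbf E[\lambda]}{M}\longrightarrow\sum_{i=1}^n\frac1i\geq 2H+45,\qquad
\frac{\mathbf E[(\lambda-\lambda')^2]}{M^2}\longrightarrow\frac{2n+1}{n+1}\sum_{i=1}^n\frac1{i^2}\leq\frac{\pi^2}3.
$$
By \eqref{eq:num} and the assumption $\chi\geq4$, we have $L^2=-(2H+5)\chi M^2$ and $(L\cdot K_{\bar\E})=(\chi+2g-2)M\geq\chi M/2$. Hence
$$
I\geq(40-4\pi^2+o(1))\chi M^2.
$$
Since $4\pi^2<40$, the result follows.
\end{proof}

\subsection{Vanishing along sections}

Let $P\in\mathcal P$. The map $\E\to B$ is smooth along $P$, so its reduction $\bar P$ is covered by \emph{adapted charts} $U$. By this we mean charts with coordinates $(t,u)$, where $t$ is an \'etale coordinate on an open subset of $B$, and $u$ is an equation of $P$. Here it is essential that $P$ is defined over $W$, and not only over $\kappa$.

Let $I_\nu\subset\OO(JU)$ be the ideal generated by the monomials $\mathbf u^\alpha=u_0^{\alpha_0}\cdots u_n^{\alpha_n}$ with $|\alpha|\geq\nu$. By (W3), it does not depend on the choice of $u$. After trivializing $L$, we let $\ord_PQ$ be the largest $\nu$ such that $Q\in I_\nu$. This condition can be tested at the generic point of $\bar P$, so $\ord_PQ$ does not depend on the chart.

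\begin{lem}\label{lem:vanish}
For every $P\in\mathcal P$, we have $\ord_PQ>M$.
\end{lem}

\begin{proof}
Let $\nu=\ord_PQ$. In an adapted chart, there is a unique expression
$$
Q\equiv\sum_{|\alpha|=\nu}\sum_\beta c_{\alpha,\beta}\,\mathbf u^\alpha\mathbf t^\beta\pmod{I_{\nu+1}},\qquad \mathbf t^\beta=t_1^{\beta_1}\cdots t_n^{\beta_n},
$$
where the $c_{\alpha,\beta}$ are regular functions on $\bar P\cap\bar U$, not all zero. Since $Q$ has weight at most $m$, only indices with $|\beta|=\sum p^i\beta_i\leq m$ occur. We order the monomials lexicographically by $(\alpha_n,\dots,\alpha_0,\beta_n,\dots,\beta_1)$.

Let $(t',u')$ be another adapted chart, with $u'=\varepsilon u$. We apply (W3) to $\varepsilon u$, and Lemma~\ref{lem:chain} to the function $t'$ on $B$. For $|\alpha|=\nu$, this gives
$$
\mathbf u'^{\alpha}\,\mathbf t'^{\beta}\equiv\varepsilon_0^{\nu}\Bigl(\frac{dt'}{dt}\Bigr)_0^{|\beta|}\mathbf u^\alpha\mathbf t^\beta+(\text{smaller monomials})\pmod{I_{\nu+1}}.
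$$
So the largest index $(\alpha,\beta)$ with $c_{\alpha,\beta}\neq0$ is the same in all charts. For this index, the expressions $c_{\alpha,\beta}(du)^{\nu}(dt)^{|\beta|}$ glue to a nonzero section of
$$
L|_{\bar P}\otimes\OO(-\bar P)|_{\bar P}^{\otimes\nu}\otimes K_{\bar B}^{\otimes|\beta|}.
$$
This line bundle must have nonnegative degree. Since $(L\cdot\bar P)\leq-2M\chi$ and $(\bar P\cdot\bar P)=-\chi$, we obtain
$$
\nu\chi\geq 2M\chi-(2n+1)M\max\{0,2g-2\}>M\chi.\qedhere
$$
\end{proof}

\subsection{Restriction to a fiber}

Let $\kappa'$ be an algebraic closure of the function field of $JB$, and let $\tau\in B^\circ(\WW(\kappa'))$ be the corresponding point. For $P\in\mathcal P$, we put $x_P=x(P)(\tau)\in\WW(\kappa')$. The components of index $0$ of these Witt vectors are pairwise distinct.

\begin{lem}\label{lem:fiber}
There is a nonzero polynomial $R\in\kappa'[X_0,\dots,X_n]$, of degree at most $M+6m$ for the grading $\deg X_i=p^i$, such that $\ord_{x_P}R>M$ for all $P\in\mathcal P$.
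\end{lem}

\begin{proof}
Let $C$ be the elliptic curve over $\kappa'$ obtained from the generic fiber of $\bar\E$, with coordinates $x_0,y_0$. The restriction of $L$ to $C$ is $\OO_C(MO)$. Since $\tau$ is generic, $Q$ has a nonzero restriction $Q_\tau$ to the fiber of $J\E\to JB$ above $\tau$. Using the charts $(t,x)$, $(t,y)$ and $(t,z)$, where $z=x/y$, we can write $Q_\tau$:
\begin{enumerate}
\item as a polynomial in $x_1,\dots,x_n$, with coefficients regular on $C\setminus C[2]$;
\item as a polynomial in $y_1,\dots,y_n$ of weight at most $m$, with coefficients regular at the points of order $2$;
\item as a polynomial in $z_1,\dots,z_n$, whose coefficients have poles of order at most $M$ at $O$.
\end{enumerate}
We compare these expressions in the ring $\kappa'(C)[x_1,\dots,x_n]$. The Witt vectors $x,y$ over this ring satisfy $y^2=x^3+a_4x+a_6$, where now $a_4,a_6\in\WW(\kappa')$.

Let $v$ be the valuation at a point of order $2$, extended monomially by $v(x_i)=0$ for $i\geq1$. We have $v(y_0)=1$. The Witt vector $(y/[y_0])^2=[y_0^{-2}](x^3+a_4x+a_6)$ has component $1$ in index $0$, and its $i$-th component has valuation at least $-2p^i$. By Lemma~\ref{lem:subring}, $y/[y_0]$ belongs to $\Lambda(v,2)$, and hence so does $y$. By (ii), $v(Q_\tau)\geq-2m$. Together with (i), this shows that
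$$
Q':=y_0^{2m}Q_\tau\in\OO(C\setminus\{O\})[x_1,\dots,x_n].
$$

Now let $v$ be the valuation at $O$, so that $v(x_0)=-2$ and $v(y_0)=-3$, and extend it monomially by $v(x_i)=-2p^i$. Then $\tilde x=x/[x_0]$ belongs to $\Lambda(v,0)$, and so does
$$
(y/[y_0])^2=[x_0^3y_0^{-2}]\,\tilde x^3+a_4[x_0y_0^{-2}]\,\tilde x+a_6[y_0^{-2}].
$$
By Lemma~\ref{lem:subring}, $z=[x_0/y_0]\,\tilde x\,(y/[y_0])^{-1}$ belongs to $\Lambda(v,0)$. By (iii), $v(Q_\tau)\geq-M$, and so $v(Q')\geq-(M+6m)$.

Let $R$ be the product of $Q'$ and its conjugate under $y_0\mapsto-y_0$. This is a nonzero polynomial in $x_0,\dots,x_n$, and $-2\deg R=v(R)\geq-2(M+6m)$.

Finally, let $P\in\mathcal P$. Since $y(P)$ is a unit on $B^\circ$, the functions $t$ and $u=x-x(P)$ define an adapted chart at the generic point of $\bar P$. By Lemma~\ref{lem:vanish}, in the local ring of our fiber at $P(\tau)$, the function $R$ lies in the ideal generated by the monomials of degree $>M$ in the components of $x-x_P$. This local ring is \'etale over that of $\Aff^{n+1}$ at $x_P$, so the two have the same completion. Hence $\ord_{x_P}R>M$.
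\end{proof}

\subsection{Proofs of the theorems in characteristic $0$}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We apply Proposition~\ref{prop:zero}, over $\kappa'$, to the polynomial of Lemma~\ref{lem:fiber}, with $\nu=M$ and $D=M+6m=(12n+7)M$. Although $M$ may depend on $p$ and on $\E$, the ratio $(n+1)D/\nu$ is the number $\theta$ fixed in \S\ref{subsec:red}. We obtain $\#\mathcal P\leq(n+1)^2\theta^{n+1}$. Each $x$-coordinate accounts for at most two points, and $\#E[2]=4$. So the number of points with $(P\cdot O)\leq H\chi$ is at most
$$
4+2(n+1)^2\bigl(12(n+1)^2\bigr)^{n+1}\leq(4n+4)^{2n+4}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
Take $H=25$, so that $n=\lceil e^{95}\rceil$ and $(4n+4)^{2n+4}\leq C_0$. If $\chi\geq e^{97}(g+s+1)$, then Theorem~\ref{thm:height} applies, and every $S$-integral point satisfies $(P\cdot O)\leq25\chi$ by Lemma~\ref{lem:mason}. This proves (ii). Otherwise $\chi$ is bounded in terms of $g$ and $s$, and (i) follows from Lemmas~\ref{lem:mason} and~\ref{lem:packing}.
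\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k$ is algebraically closed, since \eqref{eq:E} remains minimal. We have $g=0$ and $\chi\geq1$, and $E(k[t])$ is the set of $\{\infty\}$-integral points. By Lemma~\ref{lem:mason}, these satisfy $(P\cdot O)\leq24\chi+2$. If $\chi\geq4$, we apply Theorem~\ref{thm:height} with $H=25$. If $\chi\leq3$, Lemma~\ref{lem:packing} with $h=26\chi$ gives at most $24^{36}<C_0$ points.
\end{proof}

\section{An application}

Let $f\in k[t]$ be squarefree of degree $d\geq1$, and let $C_2$ and $C_3$ be the smooth projective curves defined by $x^3=-f(t)$ and $y^2=f(t)$. In \cite[\S7]{GHL}, integral points are related to sets $W_{d/2}(C_2)[2]$ and $W_{d/3}(C_3)[3]$ of torsion points on Brill--Noether loci. When $6\mid d$, these consist of the classes $[D]\in\Pic(C_\ell)[\ell]$, for $\ell=2$ and $3$ respectively, such that $D+\frac d6\,t^*(\infty)$ is linearly equivalent to an effective divisor. Bounds of order $3^d$ are given in \cite[\S8]{GHL}.

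\begin{cor}
If $k$ is algebraically closed of characteristic $0$, then $W_{d/2}(C_2)[2]$ and $W_{d/3}(C_3)[3]$ have at most $C_0$ elements, for every $d$.
\end{cor}

\begin{proof}
By \cite[Theorems~7.4~(ii) and~7.9~(ii)]{GHL}, the integral points of height at most $d/6$ on $y^2=x^3+f(t)$ map $2$-to-$1$ onto the nonzero elements of the first set, and $3$-to-$1$ onto those of the second. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\section{Positive characteristic}

Let $k$, $f$ and $E$ be as in Theorem~\ref{thm:p}, so that $\chi=\lceil d/6\rceil$. Since $f$ has a simple root, Davenport's inequality holds by a theorem of Sch\"utt and Schweizer \cite[Theorem~1.2]{SS}. As explained in \cite[\S6.1]{GHL}, it implies that every integral point $P=(x,y)$ satisfies $\deg x\leq2d-2$ and $\deg y\leq3d-3$. In particular, $(P\cdot O)\leq5\chi$, and $E(k[t])$ is finite. Also $y\neq0$, because $f$ is not a cube. We write $x^{(i)}$ for the $i$-th Hasse derivative of $x$.

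\begin{lem}\label{lem:ode}
There are absolute constants $n<\delta$ with the following property. If $\chi\geq4$, there is a nonzero $\Phi\in k[t][X_0,\dots,X_n]$, of total degree at most $\delta$ in the $X_i$, such that $\Phi(x,x^{(1)},\dots,x^{(n)})=0$ for every $(x,y)\in E(k[t])$.
\end{lem}

\begin{proof}
We take $H=5$ and use ordinary jets. That is, we put $W=\kappa=k$, $\WW(R)=R[T]/(T^{n+1})$ and $V^i[r]=rT^i$. Properties (W1)--(W3) hold with every power of $p$ replaced by $1$. With this replacement, and with $\mathrm{Fr}$ replaced by the identity, Section~\ref{sec:jets} and Lemmas~\ref{lem:RR}--\ref{lem:fiber} hold with the same proofs. The averages in the proof of Lemma~\ref{lem:RR} now depend only on $n$ and $M$, and the error term in Riemann--Roch is $O(\chi M)$ with an absolute constant. So $M$ can be taken to be an absolute constant, and we put $\delta=M+6m$.

Here $\kappa'$ is an algebraic closure of $k(t,t_1,\dots,t_n)$, and $x_P=x(t+t_1T+\dots+t_nT^n)$. Lemma~\ref{lem:fiber} gives a nonzero polynomial over $\kappa'$, of degree at most $\delta$, vanishing at all the $x_P$. The substitution $T\mapsto\sum t_iT^i$ is an automorphism of $\kappa'[T]/(T^{n+1})$. So, after a linear change of variables, the polynomial vanishes at all the points $(x,x^{(1)},\dots,x^{(n)})$. These are defined over $k(t)$, and we obtain $\Phi$ by expanding the coefficients in a $k(t)$-basis of $\kappa'$ and clearing denominators.
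\end{proof}

We now count solutions by their initial conditions, following Kopparty \cite{Kopparty}. Interpolating a differential equation and then counting its polynomial solutions is also the strategy of recent work on Reed--Solomon codes \cite{BCPZZ,Jeronimo}.

\begin{proof}[Proof of Theorem~\ref{thm:p}]
(i) All implied constants below are absolute. The finite set $E(k[t])$ is defined by cubic equations in at most $5d$ coefficients, so it has at most $3^{5d}$ elements. This suffices if $p\leq\delta$ or $\chi\leq3$, and we assume the contrary.

Let $\Phi_0=\Phi$, and let $\Phi_{i+1}$ be the derivative of $\Phi_i$ with respect to the variable $X_j$ of largest index occurring in it. Since $p>\delta$, we reach a nonzero element of $k[t]$ in at most $\delta$ steps. So it suffices to bound, for fixed $i$, the number of integral points which satisfy the equation $\Phi_i$ but not $\Phi_{i+1}$. After a translation of $t$, we may assume for all these points that $y(0)\neq0$, and that the value $\sigma$ of $\Phi_{i+1}(x,\dots,x^{(j)})$ at $t=0$ is nonzero.

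Write $x=\sum c_lt^l$. For $l\geq1$, the coefficient of $t^l$ in $\Phi_i(x,\dots,x^{(j)})=0$ gives
$$
\binom{j+l}{j}\sigma\,c_{j+l}=\Psi_l(c_0,\dots,c_{j+l-1}),
$$
where $\Psi_l$ does not depend on the point. Each monomial of $\Psi_l$ is a product of at most $\delta$ factors among $c_0,\dots,c_j$, and of factors $c_{j+l_1},\dots,c_{j+l_b}$ with $1\leq l_a<l$ and $\sum l_a\leq l$. In particular, $\sum(2l_a-1)\leq2l-2$.

We take as parameters $c_0,\dots,c_j$, $\sigma^{-1}$, $y(0)$, $y(0)^{-1}$, and those $c_{j+l}$ with $j+l\leq2d$ for which $p$ divides $\binom{j+l}j$. Their number is $N=O(1+d/p)$. By induction, each $c_{j+l}$ with $j+l\leq 2d$ is a fixed polynomial in the parameters, of degree at most $(\delta+1)(2l-1)$. Expanding the square root of $x^3+f$ at $t=0$, we see that the coefficients of $y$ are fixed polynomials of degree $O(d^2)$ in the parameters.

We have thus defined a map, of degree $O(d^2)$, from $\Aff^N$ to a space of pairs of polynomials $(x,y)$, whose image contains all our points. By B\'ezout's inequality, the closed subset of $\Aff^N$ on which $y^2=x^3+f$ has at most $O(d^2)^N$ irreducible components. The map is constant on each of them, since $E(k[t])$ is finite. This proves (i).

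(ii) There are $q^2-q-1$ elements $a\in\F_{q^2}$ for which $b=1+a^{q+1}$ is nonzero. Each of them satisfies
$$
(t+a)^{q+1}+(a^qt-1)^{q+1}=b\,(t^{q+1}+1),
$$
and so gives the six integral points
$$
x=-b^{-1/3}(t+a)^{(q+1)/3},\qquad y=b^{-1/2}(a^qt-1)^{(q+1)/2}.
$$
These points are all distinct, and $6(q^2-q-1)\geq(q+1)^2=d^2$.
\end{proof}

\end{document}
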